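\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\FM}{\mathfrak{M}}
\newcommand{\FN}{\mathfrak{N}}
\newcommand{\BPS}{\mathcal{BPS}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sN}{\mathsf{N}}
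\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sg}{\mathsf{s}}
\newcommand{\DT}{\mathsf{DT}}
\newcommand{\PT}{\mathsf{PT}}
\newcommand{\VW}{\mathsf{VW}}
\newcommand{\Hilb}{\mathsf{Hilb}}
\newcommand{\BM}{\mathrm{BM}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\baselineskip=14.5pt
\title{Curve counting on K3 orbifolds and a twined Klemm--Mari\~no formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be an automorphism of a K3 surface which acts trivially on the Picard group. We compute the Vafa--Witten invariants of the quotient orbifold, summed with signs over the twisted sectors, in every rank and divisibility. The answer is a Hecke sum of coefficients of the inverse eta product of $g$. We deduce a product formula for the corresponding Pandharipande--Thomas series in all fiber classes of the Borcea--Voisin orbifolds, for the $75$ families of order $2$ and the $24$ families of order $3$. The Enriques family gives the Klemm--Mari\~no formula, with a proof that does not use Gromov--Witten theory.
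\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Overview}
Closed formulas for Vafa--Witten invariants in all ranks are known for K3 surfaces, by Maulik and Thomas \cite{MT}, and for Enriques surfaces, by Oberdieck \cite{ObKM}. The second is equivalent to the Klemm--Mari\~no formula \cite{KM} for curve counts on the Enriques Calabi--Yau threefold. A $K$-theoretic refinement is conjectured in \cite{ObI}, where the scarcity of such formulas is also pointed out. We show that the two unrefined formulas belong to a family indexed by automorphisms of K3 surfaces, and that every member of the family is a character formula.

Let $S$ be a complex projective K3 surface and let $g$ be an automorphism of $S$ which \emph{acts trivially on $\Pic(S)$}. Then $G=\langle g\rangle$ has finite order $N$ and acts faithfully on $H^0(K_S)$. Every non-symplectic automorphism of prime order deforms to one of this kind. Consider the orbifold surface and the local Calabi--Yau threefold
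\[ Y=[S/G],\qquad X=K_Y=[K_S/G]. \]
A class $\gamma$ in the numerical Grothendieck group $K(Y)$ has an underlying Mukai vector $v(\gamma)\in H^*(S,\BZ)$. The remaining information in $\gamma$ lives on the twisted sectors. Let
\[ \VW(\gamma)\in\BQ \]
be the Joyce--Song invariant of compactly supported sheaves on $X$ of class $\gamma$ whose pullback to $K_S$ is Gieseker semistable. This is the Behrend-weighted version of the Vafa--Witten invariant of Tanaka and Thomas \cite{TT}.

Define the eta product of $g$ and the coefficients of its inverse by
\[ \eta_g(q)=q\prod_{m\geq1}\det\big(1-gq^m\,\big|\,H^*(S,\BQ)\big),\qquad \frac1{\eta_g(q)}=\sum_{d\in\BZ}c_g(d)\,q^d. \]
By G\"ottsche's formula, $c_g(d)$ is the trace of $g$ on $H^*(\Hilb^{d+1}S)$.

\begin{thm}\label{thm:VW}
For every positive Mukai vector $v$ and every $v$-generic polarization,
\[ \frac1N\sum_{\gamma\,:\,v(\gamma)=v}(-1)^{\chi(\gamma,\gamma)+1}\,\VW(\gamma)=\sum_{k|v}\frac1{k^2}\,c_{g^k}\Big(\frac{v^2}{2k^2}\Big). \]
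\end{thm}

We write $\sJ_X(v)$ for the left hand side. For $g=1$ the theorem is the multiple cover formula conjectured in \cite{Toda} and proven in \cite{MT}. For primitive $v$ the number $\sJ_X(v)$ is the Euler characteristic of the fixed locus of $g$ on a smooth moduli space. The difficulty lies in the imprimitive classes, all of which enter the curve counts below.

\subsection{Pandharipande--Thomas theory}
Assume that $N\in\{2,3\}$. Let $G$ act on an elliptic curve $E$, fixing the origin, so that the volume form of $S\times E$ is preserved. The \emph{Borcea--Voisin orbifold}
\[ \CX=[(S\times E)/G] \]
is a projective Calabi--Yau orbifold with $H^1(\CO_{\CX})=0$. There are $75$ families for $N=2$ \cite{Nik} and $24$ for $N=3$ \cite{AS}. The action on $E$ has $\ell=4$, respectively $\ell=3$, fixed points. Each fixed point $b$ gives an embedding $\iota_b:Y\hookrightarrow\CX$ with image $Y_b$.

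A numerical class on $\CX$ is \emph{vertical} if it has the form $\alpha=\sum_b\iota_{b*}\gamma_b$. Every sheaf supported on finitely many fibers of $\CX\to E/G$ has a vertical class. The Mukai vector and the sign
\[ v(\alpha)=\sum_bv(\gamma_b),\qquad \sg(\alpha)=(-1)^{\sum_b\chi(\gamma_b,\gamma_b)} \]
depend only on $\alpha$, see Lemma~\ref{lemma:sign}. If $v(\alpha)=(0,\beta,n)$, let $\PT_\alpha\in\BZ$ be the virtual count of stable pairs on $\CX$ of class $\alpha$. We form the series
\[ \sZ=\sum_{\beta,n}\ \sum_{\alpha\,:\,v(\alpha)=(0,\beta,n)}(-1)^{\chi(\alpha)}\sg(\alpha)\,\PT_\alpha\ p^nQ^\beta. \]
Let $\Exp^{(N)}$ be the plethystic exponential with the multiples of $N$ left out:
\[ \Exp^{(N)}\big(f(x_1,x_2,\ldots)\big)=\exp\Big(\sum_{k\geq1,\ N\nmid k}\frac{f(x_1^k,x_2^k,\ldots)}k\Big). \]

\begin{thm}[Twined Klemm--Mari\~no formula]\label{thm:PT} We have
\[ \sZ=\Exp^{(N)}\Big(\ell\sum_{\beta>0}\sum_{n\in\BZ}\omega_g(n,\beta^2/2)\,p^nQ^\beta\Big), \]
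where $\beta$ runs over the effective classes on $S$ and, with $a=e(S^g)$ and $\Theta$ as in \eqref{theta},
\[ \sum_{n,d}\omega_g(n,d)\,p^nq^d=\frac1{\Theta(p,q)^2\,\eta_g(q)}=\frac1{\Theta(p,q)^2\,\eta(q)^a\,\eta(q^N)^{(24-a)/N}}. \]
\end{thm}

Stable pair invariants are deformation invariant, so our assumption on $\Pic(S)$ excludes none of the $99$ families. If $g$ is an Enriques involution, then $\alpha$ is determined by $v(\alpha)$ and Theorem~\ref{thm:PT} is the Klemm--Mari\~no formula, see Section~\ref{subsec:Enriques}. The proof in \cite{ObKM} uses Gromov--Witten theory and a holomorphic anomaly equation, while ours uses only sheaves. It also explains the restriction to odd $k$ in that formula: the $k$-th term of the logarithm carries the factor $e(E^{g^k})$, which vanishes when $g^k=1$.

\subsection{The method and earlier work}
Let $\sB(v)$ be the BPS cohomology of semistable sheaves of class $v$ on $S$, recalled in Section~\ref{subsec:BPS}. It is a representation of $G$. Theorem~\ref{thm:VW} follows from the next two results, which hold under the same hypotheses.

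\begin{thm}[Fixed point formula]\label{thm:fixed}
$\displaystyle \sJ_X(v)=\sum_{k|v}\frac1{k^2}\Tr\big(g^k\,\big|\,\sB(v/k)\big)$.
\end{thm}

\begin{thm}\label{thm:character}
$\Tr(g\,|\,\sB(v))=c_g(v^2/2)$.
\end{thm}

Both proofs use the structure theory of Davison, Hennecart and Schlegel Mejia \cite{DHSM}. The main input for Theorem~\ref{thm:character} is the work of Davison, Hennecart, Kinjo, Schiffmann and Vasserot \cite{DHKSV} on one-dimensional sheaves. In general there is no $G$-equivariant Fourier--Mukai transform which takes $v$ to rank zero. We show instead that the action of $g$ extends to an algebraic action of the orthogonal group of $v^\perp$, and we conjugate $g$ inside this group. This extends a method of Markman \cite{Markman} to imprimitive vectors.

To pass to stable pairs we use Toda's wall-crossing \cite{Toda}, as in \cite{ObKM,ObI}. When $g\neq1$ has fixed points, the Euler pairing between vertical classes is no longer zero, so the individual invariants are subject to wall-crossing. Summing over twisted sectors removes this dependence. Covering formulas of this type for quivers are studied by Aspman, Closset, Furrer and Manschot \cite{ACFM}, who formulate a general conjecture. For symplectic automorphisms, twined Katz--Klemm--Vafa series were proposed in \cite{CDHK}, and related curve counts appear in \cite{BO,BP}.

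\subsection{Plan of the paper}
Section~\ref{sec:background} fixes conventions. In Section~\ref{sec:moduli} we study moduli of sheaves on $S$ and prove Theorem~\ref{thm:character}. Section~\ref{sec:fixed} contains the proof of Theorem~\ref{thm:fixed}. In Section~\ref{sec:BV} we prove Theorem~\ref{thm:PT} and work out two examples.

\subsection{What remains open}
Our results concern unrefined invariants, and we do not address the $K$-theoretic conjecture of \cite{ObI}. If $g\neq1$ has fixed points, we determine the signed sums above and not their individual terms.

\section{Background}\label{sec:background}
\subsection{Conventions}
We write $e(Z,f)$ for the Euler characteristic weighted by a constructible function $f$. Traces on graded vector spaces are supertraces. For a $G$-equivariant constructible complex $\CF$ on a variety $Z$ we have the Lefschetz formula
\begin{equation}\label{Lefschetz}
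\Tr\big(g\,|\,H_c^*(Z,\CF)\big)=e\big(Z^g,\ z\mapsto\Tr(g\,|\,\CF_z)\big).
\end{equation}

For a graded mixed Hodge structure $U$ with a $G$-action set
\[ [U]_g=\sum_{i,j}(-1)^i\Tr\big(g\,|\,\mathrm{Gr}^W_jU^i\big)\,u^j. \]
For a variety or quotient stack $Z$ with a $G$-action let $[Z]_g=[H_c^*(Z,\BQ)]_g\in\BQ((u^{-1}))$. This is multiplicative, and additive over stratifications; strata which are not preserved by $g$ contribute zero. An affine bundle or vector bundle stack of relative dimension $r$ multiplies it by $u^{2r}$. If $Z$ is a variety, then $[Z]_g$ is a polynomial with value $e(Z^g)$ at $u=1$.

Suppose that $G$ acts on a finite set $I$, and compatibly on $U=\bigoplus_{0\neq d\in\BN^I}U_d$. Write $|d|=\sum_id_i$ and $d^{(k)}=d+gd+\cdots+g^{k-1}d$. The character of the symmetric algebra is
\begin{equation}\label{Sym}
\sum_{d=gd}[\Sym(U)_d]_g\,z^d=\exp\Big(\sum_{k\geq1}\frac1k\sum_{d=g^kd}[U_d]_{g^k}(u^k)\,z^{d^{(k)}}\Big).
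\end{equation}

\subsection{Jacobi forms}
We use $\eta(q)=q^{1/24}\prod_{m\geq1}(1-q^m)$ and
\begin{equation}\label{theta}
\Theta(p,q)=(p^{1/2}-p^{-1/2})\prod_{m\geq1}\frac{(1-pq^m)(1-p^{-1}q^m)}{(1-q^m)^2}.
\end{equation}
For $|q|<|p|<1$ there is the classical expansion (see \cite[Sec.~2.2]{ObI})
\begin{equation}\label{thetaexp}
\frac1{\Theta(p,q)^2}=\sum_{r,n\geq0}(n+2r)\,p^nq^{r(r+n)}+\sum_{r,n>0}(n+2r)\,p^{-n}q^{r(r+n)}.
\end{equation}

\subsection{Generalized Donaldson--Thomas invariants}\label{subsec:DT}
Let $\FN=\bigsqcup_\gamma\FN_\gamma$ be the stack of semistable objects of a fixed phase, and let $\nu$ be its Behrend function. In the motivic Hall algebra define
\[ \epsilon_\gamma=\sum_{l\geq1}\frac{(-1)^{l-1}}l\sum_{\substack{\gamma_1+\cdots+\gamma_l=\gamma\\ \gamma_i\neq0}}[\FN_{\gamma_1}]*\cdots*[\FN_{\gamma_l}]. \]
By Joyce's no-poles theorem, $(\BL-1)\epsilon_\gamma$ has a weighted Euler characteristic, and the invariant of \cite{JS} is $\DT(\gamma)=-e((\BL-1)\epsilon_\gamma,\nu)$.

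Thus $\DT(\gamma)$ is the integral of a constructible function on the moduli space of polystable objects. Its value at a point $F$ is the \emph{contribution} of $F$. Write the fiber of $\FN$ over $F$ as $[Z/\Aut(F)]$, where $\Aut(F)$ is a product of general linear groups. The stacks of filtrations in $\epsilon_\gamma$ are the attracting loci in $Z$ of cocharacters of this group, divided by the corresponding parabolic subgroups. Hence the contribution of $F$ depends only on the action of $\Aut(F)$ on $Z$ and on $\nu|_Z$.

\section{Moduli of semistable sheaves on K3 surfaces}\label{sec:moduli}
\subsection{BPS cohomology}\label{subsec:BPS}
A Mukai vector $v=(r,\beta,s)$ has square $v^2=\beta^2-2rs$. It is \emph{positive} if $r>0$, or if $r=0$ and $\beta$ is effective, or if $r=\beta=0$ and $s>0$. Write $v=mv_0$ with $m>0$ and $v_0$ primitive. A polarization $H$ is \emph{$v$-generic} if all stable factors of semistable sheaves of class $v$ have classes in $\BZ v_0$. Such polarizations exist unless $r=s=0$. We then call $(S,H,v)$ a \emph{generic triple}.

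Let $\pi:\FM(v)\to M(v)$ be the map from the stack of semistable sheaves to its moduli space. By \cite[Thms.~1.1 and 1.7]{DHSM} there are pure Hodge modules $\BPS_{jv_0}$ on $M(jv_0)$ such that the Hall product induces an isomorphism
\begin{equation}\label{PBW}
\Sym\Big(\bigoplus_{j\geq1}\BPS_{jv_0}\otimes H^*(B\BC^*)\Big)\xrightarrow{\ \sim\ }\bigoplus_{j\geq0}\pi_*\BD\BQ_{\FM(jv_0)}\otimes\BL^{(jv_0)^2/2}
\end{equation}
in the range $j\leq m$. Here $\Sym$ is taken with respect to the direct sum of sheaves, and $\BL=H_c^*(\mathbb A^1)$. We set $\sB(v)=H^*(M(v),\BPS_v)$.

The modules $\BPS_{jv_0}$ form a Lie subalgebra of the zeroth perverse cohomology of the right hand side. It is generated by the summands with full support if $v_0^2>0$, and by the summands supported on the small diagonals if $v_0^2=0$. The group $G$ preserves these summands and the Hall product. It also preserves the determinant line bundle through which $H^*(B\BC^*)$ acts. The sign twist of \cite{DHSM} is trivial, because the Mukai pairing on $\BZ v_0$ takes even values. Therefore \eqref{PBW} is $G$-equivariant.

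\subsection{Local structure}
For a polystable sheaf $F$ let $K=\Aut(F)$, and let $\mu:\Ext^1(F,F)\to\Ext^2(F,F)$ be the Yoneda square. We need the usual quiver model in an equivariant and in a relative form.

\begin{lemma}\label{lemma:local}
Let $F$ be polystable of class $v$.
\begin{enumerate}
\item[(i)] If $F$ is $G$-linearized, then \'etale locally on $M(v)$ around $F$, and $G$-equivariantly, the map $\pi$ is isomorphic to $[\mu^{-1}(0)/K]\to\mu^{-1}(0)/\!/K$ around the origin.
\item[(ii)] For a family of generic triples over a smooth variety $T$, the relative stack is, \'etale locally on the relative moduli space, the product of this model with $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (i) let $T$ be a point and $\Gamma=K\rtimes G$. In case (ii) let $\Gamma=K$. The stable summands of $F$ have classes in $\BZ v_0$, so they deform over $T$. After an \'etale base change we may assume that $T$ is affine, that $F$ extends to a family of polystable sheaves of constant type, and that the $\Ext$ bundles are trivialized compatibly with Serre duality. Then $\mu$ is constant over $T$.

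In both cases homotopy transfer, with a $\Gamma$-invariant splitting, presents the completed stack as the quotient by $K$ of the zero locus of a formal $\Gamma$-equivariant map
\[ \kappa=\mu+(\text{terms of degree}\geq3):\Ext^1(F,F)\to\Ext^2(F,F) \]
with coefficients in $\CO(T)$. By formality \cite{BZ}, for every $t\in T$ the map $\kappa_t$ becomes $\mu$ after a change of coordinates and multiplication by a matrix of functions, both with leading term the identity. Transporting the Euler vector field $\xi_1$, we obtain
\begin{equation}\label{Euler}
\xi(\kappa_t)=B\kappa_t,\qquad \xi=\xi_1+\xi_2+\cdots,\quad B=2+B_1+B_2+\cdots,
\end{equation}
where the vector field $\xi_i$ and the matrix $B_i$ have coefficients of degree $i$. The existence of such a relation is preserved by changes of the above kind.

Suppose that $\kappa=\mu+c+\cdots$ with $c$ homogeneous of degree $n\geq3$. The degree $n$ part of \eqref{Euler} is $(n-2)c_t=B_{n-2}\mu-\xi_{n-1}(\mu)$. So every $c_t$ lies in the image of the $\Gamma$-equivariant linear map $(\xi',B')\mapsto B'\mu-\xi'(\mu)$. Since $\Gamma$ is reductive, this map has an equivariant section over its image. Applying the section to $c$ gives an equivariant change, defined over $T$, which removes $c$. By induction we may take $\kappa=\mu$.

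The formal statements imply the \'etale local ones by equivariant Artin approximation and Luna's fundamental lemma \cite{AHR}. In case (i) we apply these to $[\FM(v)/G]$.
\end{proof}

\subsection{Tautological classes}
In this subsection $v_0^2=2d>0$ and coefficients are complex. The stack $\FM(v)$ is irreducible of dimension $v^2+1$ \cite{KLS}. Let $\Lambda=H^*(S,\BC)$, and let $\sD$ be the symmetric algebra on one copy of $\Lambda$ in each degree $2i>0$. With $\CF$ the universal sheaf, send the generator $\lambda$ of degree $2i$ to the degree $2i$ part of the Mukai pairing
\[ \big\langle\mathrm{ch}(\CF)\sqrt{\mathrm{td}_S},\,\lambda\big\rangle\in H^*(\FM(v)). \]
Capping with the fundamental class gives a map $\sD\to H_*^{\BM}(\FM(v))$. Let $I(v)$ be its kernel and $\sT(v)$ its image. The stabilizer $\mathrm O(v^\perp)$ of $v$ in $\mathrm O(\Lambda)$ acts algebraically on $\sD$.

We use three known results.
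\begin{enumerate}
\item[(A)] Any two generic triples with the same $m$ and $d$ are connected by a chain of two kinds of moves. The first is a deformation of generic triples. The second is a derived equivalence, possibly composed with the derived dual, which identifies the semistable sheaves. This is how Perego and Rapagnetta prove that the moduli spaces are deformation equivalent \cite{PR}.
\item[(B)] Let $(S_0,h)$ have Picard group $\BZ h$ with $h^2=2d$, and let $v=(0,mh,0)$ and $v'=(0,mh,1)$. Then $\bigoplus_j\sT(jv_0)$ is a Lie algebra whose enveloping algebra is the Hall algebra $\bigoplus_jH_*^{\BM}(\FM(jv_0))$. The length one Hecke operator attached to $h$, applied to tautological classes on the stack of all sheaves, induces a graded isomorphism $\sT(v)\to H_*^{\BM}(\FM(v'))$. See \cite[Thms.~1.4--1.6]{DHKSV}.
\item[(C)] For $v'$ primitive, the monodromy action on $H^*(M(v'))$ extends to an algebraic action of $\mathrm O(v'^\perp)$. A complex isometry from $v'$ to the Mukai vector of a Hilbert scheme identifies this representation with the cohomology of the Hilbert scheme. See \cite{Markman} and \cite{ObUniv}.
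\end{enumerate}

\begin{prop}\label{prop:taut}
Let $(S,H,v)$ be a generic triple with $v^2>0$.
\begin{enumerate}
\item[(i)] The symmetrized Hall product $\Sym\big(\bigoplus_j\sT(jv_0)\big)\to\bigoplus_jH_*^{\BM}(\FM(jv_0))$ is an isomorphism in the range $j\leq m$.
\item[(ii)] The subspace $I(v)$ is stable under $\mathrm O(v^\perp)$.
\item[(iii)] Let $a\in\mathrm O(v^\perp)$ fix a non-degenerate plane in $v^\perp$ pointwise. Choose $a'\in\mathrm O(H^2(S,\BC))$ conjugate to $a$ in $\mathrm O(\Lambda)$. Up to an even shift, the graded trace of $a$ on $\sT(v)$ equals that of $a'$ on $H^*(\Hilb^{v^2/2+1}S)\otimes H^*(B\BC^*)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1.} We claim that each move in (A) preserves statement (i), and induces an isometry of integral Mukai lattices which matches the vectors $v$ and the subspaces $I(v)$.

For an equivalence this follows from Grothendieck--Riemann--Roch. The derived dual reverses the Hall product, which does not affect (i). On $\sD$ it acts by $\lambda\mapsto\lambda^\vee$ together with the sign $(-1)^i$ in degree $2i$, and this sign preserves graded subspaces.

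Consider a deformation over $T$. By Lemma~\ref{lemma:local}(ii) the complex $\pi_*\BD\BQ$ on the relative moduli space is locally a product with $T$. This space is proper over $T$. Hence the groups $H_*^{\BM}(\FM_t(jv_0))$, $j\leq m$, form local systems. Fundamental classes, tautological classes and Hall products are defined over $T$ and commute with restriction to the fibers, so they are flat. This proves the claim.

For the triple in (B), statement (i) is the Poincar\'e--Birkhoff--Witt theorem. So (i) holds in general, and it suffices to prove (ii) and (iii) for that triple.

\emph{Step 2.} Let $\mathsf G\subset\mathrm O(v^\perp)$ be the stabilizer of $I(v)$, an algebraic group. Take any generic triple of Picard rank one with the same $m$ and $d$, and let $\Pi$ be the rank two lattice of algebraic classes orthogonal to its Mukai vector. The monodromy group of polarized K3 surfaces is Zariski dense in the orthogonal group of the primitive cohomology. By Step 1 we obtain a primitive embedding $\Pi\subset v^\perp$ such that $\mathsf G$ contains $\mathrm O(\Pi^\perp)\cong\mathrm O(21)$. Complements are taken inside $v^\perp$.

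Identify $\mathfrak{so}(v^\perp)$ with $\wedge^2v^\perp$. If two subspaces $A,A'$ share a non-isotropic vector $c$, then $\wedge^2A$ and $\wedge^2A'$ generate $\wedge^2(A+A')$. Indeed, $[x\wedge c,c\wedge y]$ is a non-zero multiple of $x\wedge y$ for $x,y\perp c$. Two subspaces of dimension at least $21$ in $v^\perp\cong\BC^{23}$ always share such a vector. So (ii) follows once we show that the lattices $\Pi$ have zero intersection.

Suppose that a primitive vector $x$ lies in all of them. For the triple in (B) the lattice $\Pi=H^0\oplus H^4$ is unimodular, so $x$ has divisibility one in the integral lattice $v^\perp$. For $v_0=(1,0,-d)$ on a surface with polarization $h_e$ of degree $2e$, the lattice $\Pi$ has the basis $\delta=(1,0,d)$, $h_e$. The vector $\delta$ has divisibility $2d$ in $v^\perp$. Hence for every $e\geq1$ there are integers $y$ and $z\neq0$ with
\[ x^2=2ez^2-2dy^2. \]
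Taking $e/d$ not a square shows that $x^2\neq0$. Taking $e=dk^2$ then gives $|x^2|=2d\,|kz-y|\,|kz+y|\geq k$ for every $k$, a contradiction.

\emph{Step 3.} By Witt's theorem $a$ is conjugate in $\mathrm O(v^\perp)$ to an element of $\mathrm O(h^\perp)$, where $h^\perp\subset H^2(S_0,\BC)$. By (B) the Hecke operator gives a surjection
\[ \sD\to H_*^{\BM}(\FM(v'))\cong H^*(M(v'))\otimes H^*(B\BC^*) \]
with kernel $I(v)$. Only the bounded family of sheaves which differ from a stable sheaf of class $v'$ by one modification enters its definition. The map therefore spreads out over a dense open subset of the moduli of polarized K3 surfaces, and it commutes with monodromy. By Zariski density it is $\mathrm O(h^\perp)$-equivariant. Now (iii) follows from (C).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:character}}
If $v^2<-2$, both sides vanish. If $v^2=-2$, then $M(v)$ is a point and both sides are $1$.

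Let $v^2=0$. Then $M(v_0)$ is a K3 surface with $H^2(M(v_0))=v_0^\perp/v_0$, and $\BPS_v$ is the shifted constant sheaf on the small diagonal $M(v_0)\subset M(v)$ \cite{DHSM}. At a fixed point of this diagonal the local model is the stack of pairs of commuting matrices. The action of $g$ on it factors through the connected group $\mathrm{GL}_2$, so it is trivial on homology. By \eqref{PBW} it is trivial on the stalk of $\BPS_v$. Then \eqref{Lefschetz} gives
\[ \Tr(g\,|\,\sB(v))=e(M(v_0)^g)=\Tr(g\,|\,H^*(S))=c_g(0). \]

Let $v^2>0$. Compare the cohomology of \eqref{PBW} with Proposition~\ref{prop:taut}(i). Both isomorphisms are $G$-equivariant. By induction on $m$ we find $\sB(v)\otimes H^*(B\BC^*)\cong\sT(v)$ as graded representations of $G$, up to an even shift. The automorphism $g$ acts on $\sT(v)$ through its image in $\mathrm O(v^\perp)$. Its fixed space in $v^\perp$ is non-degenerate, and has dimension at least two because $g$ fixes $H^0$, $H^4$ and the polarization. So Proposition~\ref{prop:taut}(iii) applies with $a=a'=g$. Cancelling the factor $H^*(B\BC^*)$ proves the theorem. \qed

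\section{A fixed point formula}\label{sec:fixed}
The Lefschetz formula does not apply to Artin stacks. We apply it to framed moduli spaces of the local models, and then remove the framing on both sides.

\subsection{The quiver case}
Let $\{F_i\}_{i\in I}$ be a finite set of pairwise non-isomorphic stable sheaves with the same reduced Hilbert polynomial, which is permuted by $g$. Since $G$ is cyclic, we can choose a linearization of $\bigoplus_iF_i$. For an $I$-graded vector space $V$ of dimension $d\in\BN^I$ let $F_d=\bigoplus_iV_i\otimes F_i$, with automorphism group $K_d$ and Yoneda square $\mu_d$. Define
\[ \Rep_d=\Ext^1(F_d,F_d)\oplus\Hom(F_d,F_d\otimes K_S),\qquad W(x,\phi)=\mathrm{tr}(\phi\circ\mu_d(x))\in H^2(K_S)=\BC. \]
These are the representation spaces of a symmetric quiver $\sQ$ with a cubic potential. The group $G$ acts on the union of the stacks $\CR_d=[\Rep_d/K_d]$ and preserves $W$.

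The $G$-equivariant representations of $\sQ$ are the representations of a second quiver $\sQ'$, whose vertices are the simple modules over $\BC^I\rtimes G$. It inherits a cubic potential, but it need not be symmetric. We denote the Euler forms of both quivers by $\langle-,-\rangle$. For a dimension vector $\gamma$ of $\sQ'$ let $d(\gamma)$ be the underlying dimension vector, and let $f(\gamma)=\dim V^G$. Summing over the characters $\rho$ of $G$ gives
\begin{equation}\label{average}
\sum_\rho f(\gamma\otimes\rho)=|d(\gamma)|,\qquad\sum_\rho\langle\gamma',\gamma\otimes\rho\rangle=\langle d(\gamma'),d(\gamma)\rangle=\sum_\rho\langle\gamma\otimes\rho,\gamma'\rangle.
\end{equation}
Let $\DT(\gamma)$ be the invariant of $(\sQ',W)$ for the trivial stability condition. Set
\[ j(\gamma)=(-1)^{\langle\gamma,\gamma\rangle+1}\DT(\gamma),\qquad\sJ(d)=\frac1N\sum_{d(\gamma)=d}j(\gamma), \]
and
\[ A(z)=\sum_{d=gd}u^{\chi(F_d,F_d)}\big[\mu_d^{-1}(0)/K_d\big]_g\,z^d. \]

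\begin{prop}\label{prop:quiver}
The coefficients of $A(u^2z)/A(z)$ are Laurent polynomials in $u$, and
\[ \frac{A(u^2z)}{A(z)}\bigg|_{u=1}=\exp\Big(\sum_{d=gd}|d|\,\sJ(d)\,z^d\Big). \]
\end{prop}

\begin{proof}
Let $\CN_d$ be the moduli space of representations $V$ of $\sQ$ together with a vector which generates $V$. It is a smooth variety, and $W$ is a function on it.

\emph{Step 1.} This is an equivariant form of a standard motivic computation \cite{BBS,MMNS}. For $Z=\CR_d$ or $Z=\CN_d$ set
\[ [Z]^W_g=[W^{-1}(0)]_g-[W^{-1}(1)]_g. \]
Scaling $\phi$ commutes with $G$ and trivializes $W$ over $\BC^*$. It follows that $[-]^W_g$ is multiplicative for products equipped with the sum of the functions.

The function $W$ is linear in $\phi$. Over the locus $\mu_d\neq0$ its two fibers are affine bundles of the same rank, and they cancel. Thus $[\CR_d]^W_g=u^{2\dim K_d}[\mu_d^{-1}(0)/K_d]_g$. Since $\langle d,d\rangle=-\dim\Ext^1(F_d,F_d)$, we get
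\[ A(z)=\sum_{d=gd}u^{\langle d,d\rangle}[\CR_d]^W_g\,z^d. \]
The stack of representations with an arbitrary vector is a vector bundle of rank $|d|$ over $\CR_d$. Stratify it by the dimension $d'$ of the subrepresentation generated by the vector. The stratum is a vector bundle stack over $\CN_{d'}\times\CR_{d-d'}$ of relative dimension $-\langle d-d',d'\rangle$, and $W$ is pulled back from this product. The Euler form of $\sQ$ is symmetric, so
\[ \frac{A(u^2z)}{A(z)}=\sum_{d=gd}u^{\langle d,d\rangle}[\CN_d]^W_g\,z^d. \]
This proves the first assertion.

\emph{Step 2.} A point of $\CN_d$ has no automorphisms. A fixed point therefore carries a unique equivariant structure for which the generating vector is invariant. So $\CN_d^g$ is the disjoint union, over all $\gamma$ with $d(\gamma)=d$, of the moduli spaces $\CN_\gamma$ of framed representations of $\sQ'$ with framing $f$. The space $\CN_\gamma$ is smooth of dimension $f(\gamma)-\langle\gamma,\gamma\rangle$.

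The Behrend function of $\Crit(W)\subset\CN_\gamma$ is $(-1)^{\dim\CN_\gamma}(1-e(\mathrm{MF}))$, where $\mathrm{MF}$ is the Milnor fiber \cite{Behrend}. The space $\CN_\gamma$ is proper over an affine cone, which is contracted by scaling all arrows, and $W$ is a homogeneous function on this cone. Hence $e(W^{-1}(1))$ is the integral of $e(\mathrm{MF})$ over the fiber above the vertex. By scaling invariance it is also the integral over $W^{-1}(0)$. We conclude that
\[ [\CN_d]^W_g\big|_{u=1}=\sum_{d(\gamma)=d}n_\gamma,\qquad n_\gamma=(-1)^{f(\gamma)+\langle\gamma,\gamma\rangle}\,e\big(\Crit(W|_{\CN_\gamma}),\nu\big). \]

\emph{Step 3.} Let $\bar\chi(\gamma',\gamma)=\langle\gamma',\gamma\rangle-\langle\gamma,\gamma'\rangle$. The framed invariants of $(\sQ',W)$ are expressed through the $\DT(\gamma)$ by \cite[Thm.~7.23]{JS}. We have
\[ \langle\gamma+\gamma',\gamma+\gamma'\rangle\equiv\langle\gamma,\gamma\rangle+\langle\gamma',\gamma'\rangle+\bar\chi(\gamma',\gamma)\pmod2, \]
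so the signs in that formula are absorbed by our normalizations. It becomes
\[ n_\gamma=\sum_{l\geq0}\frac1{l!}\sum_{\gamma_1+\cdots+\gamma_l=\gamma}\ \prod_{i=1}^l\Big(f(\gamma_i)-\bar\chi(\gamma_1+\cdots+\gamma_{i-1},\gamma_i)\Big)\,j(\gamma_i). \]
Sum over all $\gamma_i$ with prescribed $d(\gamma_i)=d_i$, starting with $\gamma_l$, which occurs only in the last factor. Tensoring with a character is an autoequivalence which preserves $W$, so $j(\gamma_l\otimes\rho)=j(\gamma_l)$. By \eqref{average} the last factor sums to $|d_l|\,\sJ(d_l)$, whatever the other $\gamma_i$ are. Continuing with $\gamma_{l-1},\ldots,\gamma_1$ gives the exponential.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fixed}}
A semistable sheaf on $K_S$ is a semistable sheaf $F$ on $S$ with a map $\phi:F\to F\otimes K_S$. By scaling $\phi$, only polystable sheaves on the zero section contribute to the Euler characteristic which defines $\VW(\gamma)$. So $\sJ_X(v)$ is the integral over $M(v)^g$ of a constructible function $\sJ_X(F)$.

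Fix $F\in M(v)^g$. Let $\{F_i\}_{i\in I}$ be its stable summands, so that $F=F_d$. The stack of pairs $(F,\phi)$ is the Lie algebra of the inertia of $\FM(v)$, twisted by the character $H^0(K_S)$. By Lemma~\ref{lemma:local}(i) it is locally and $G$-equivariantly isomorphic to
\[ \big[\{(x,\phi):\mu_d(x)=0,\ [\phi,x]=0\}/K_d\big]=[\Crit(W)/K_d]. \]
Passing to equivariant objects identifies the stack of sheaves on $X$ near $F$ with the stack of representations of $(\sQ',W)$ near the nilpotent ones. Under this identification $\langle\gamma,\gamma\rangle\equiv\chi(\gamma,\gamma)$ modulo $2$, by Serre duality on $Y$. By scaling the arrows, only nilpotent representations contribute to $\DT(\gamma)$. Section~\ref{subsec:DT} now shows that $\sJ_X(F)=\sJ(d)$.

Since the local model is a cone, the stalk of $\pi_*\BD\BQ$ at $F_d$ is $H_*^{\BM}([\mu_d^{-1}(0)/K_d])$. Its dual is the compactly supported cohomology of this stack. The same holds for every invariant $d'\leq d$. Take stalks in \eqref{PBW}, dualize, and apply \eqref{Sym}. In all degrees $\leq d$ we obtain
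\[ A(z)=\exp\Big(\sum_{k\geq1}\frac1k\sum_{d'=g^kd'}\frac{b_{k,d'}(u^k)}{1-u^{-2k}}\,z^{d'^{(k)}}\Big),\qquad b_{k,d'}=\big[(\BPS_{F_{d'}})^\vee\big]_{g^k}. \]
The $b_{k,d'}$ are Laurent polynomials. The stalks are rational representations, so $b_{k,d'}(1)=\Tr(g^k\,|\,\BPS_{F_{d'}})$. The quotient $(u^{2k|d'|}-1)/(1-u^{-2k})$ has value $|d'|$ at $u=1$, and $|d'^{(k)}|=k|d'|$. Proposition~\ref{prop:quiver} therefore gives
\[ \sJ_X(F)=\sum_{k\geq1}\frac1{k^2}\sum_{F'}\Tr\big(g^k\,|\,\BPS_{F'}\big), \]
where $F'$ runs over the polystable sheaves fixed by $g^k$ with $F'\oplus gF'\oplus\cdots\oplus g^{k-1}F'\cong F$. As $g$ acts trivially on $\Pic(S)$, such an $F'$ has class $v/k$. Integrating over $F\in M(v)^g$ yields
\[ \sJ_X(v)=\sum_{k|v}\frac1{k^2}\,e\Big(M(v/k)^{g^k},\ F'\mapsto\Tr\big(g^k\,|\,\BPS_{F'}\big)\Big), \]
and the theorem follows from \eqref{Lefschetz}. \qed

\medskip
Applying Theorem~\ref{thm:character} to each power of $g$ completes the proof of Theorem~\ref{thm:VW}.

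\section{Invariants of Borcea--Voisin orbifolds}\label{sec:BV}
From now on $N\in\{2,3\}$ and $\CX=[(S\times E)/G]$.

\subsection{Signs}
For a vertical class $\alpha$ we extend the sign to rank one by
\[ \sg([\CO_\CX]-\alpha)=(-1)^{\chi(\alpha)}\sg(\alpha). \]

\begin{lemma}\label{lemma:sign}
The sign $\sg$ is well defined on numerical classes. If $\alpha'$ is vertical and $\alpha$ is vertical or of rank one as above, then
\begin{equation}\label{quadratic}
\sg(\alpha+\alpha')=(-1)^{\chi(\alpha,\alpha')}\sg(\alpha)\,\sg(\alpha').
\end{equation}
Moreover, $\sg$ is invariant under tensoring with line bundles pulled back from $[E/G]$.
\end{lemma}

\begin{proof}
The normal bundle of $Y_b$ is $K_Y$, so
\[ \chi(\iota_{b*}\gamma,\iota_{c*}\gamma')=\delta_{bc}\big(\chi(\gamma,\gamma')-\chi(\gamma',\gamma)\big). \]
This gives \eqref{quadratic} for tuples $(\gamma_b)$. Suppose that $\sum_b\iota_{b*}\gamma_b$ is numerically trivial. Pairing with vertical classes shows that $\chi(\gamma_b,-)=\chi(-,\gamma_b)$. Hence $\sum_b\chi(\gamma_b,\gamma_b)\equiv\chi(\gamma,\gamma)$ modulo $2$, where $\gamma=\sum_b\gamma_b$. Pairing with classes pulled back from $Y$ shows that $\gamma=0$. So $\sg$ and $v$ descend to numerical classes. The rank one case of \eqref{quadratic} follows from the definition.

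The line bundles from $[E/G]$ are generated by the $\CL=\CO(-Y_b)$. Tensoring with $\CL$ multiplies each $\gamma_c$ by a character, so it preserves the sign of vertical classes. We have $\sg(\CL)=(-1)^{\chi(\CO_Y)+\chi(\CO_Y,\CO_Y)}=1$. By \eqref{quadratic}, $\sg([\CL]-\alpha\otimes\CL)=(-1)^{\chi(\alpha)}\sg(\alpha)$, which is the claim in rank one.
\end{proof}

\subsection{Sheaves supported on fibers}
Let $\DT_\CX(\alpha)$ be the generalized Donaldson--Thomas invariant of a vertical class, and define
\[ \sJ_\CX(v)=-\frac1N\sum_{v(\alpha)=v}\sg(\alpha)\,\DT_\CX(\alpha). \]

\begin{prop}\label{prop:DT}
For $v$ positive and a $v$-generic polarization,
\[ \sJ_\CX(v)=\ell\sum_{k|v,\ N\nmid k}\frac1{k^2}\,c_g\Big(\frac{v^2}{2k^2}\Big). \]
\end{prop}

\begin{proof}
Sheaves over different points of $E/G$ commute in the Hall algebra, so only sheaves over a single point contribute to the logarithm $\epsilon_\alpha$. Near $Y_b$ the orbifold $\CX$ is analytically isomorphic to $X$. Hence each of the $\ell$ fixed points contributes $\sJ_X(v)$.

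A sheaf over a free orbit is the same as a sheaf of class $v/N$ near one fiber of $S\times E$. Its sign is $+1$, because the induced class $\gamma\in K(Y)$ has $\chi(\gamma,\gamma)=-N(v/N)^2$, which is even. By Theorem~\ref{thm:VW} for the trivial group, a free orbit contributes
\[ \frac1N\sum_{k|(v/N)}\frac1{k^2}\,c_1\Big(\frac{v^2}{2N^2k^2}\Big)=N\sum_{k|v,\ N|k}\frac1{k^2}\,c_1\Big(\frac{v^2}{2k^2}\Big). \]
The space of free orbits has Euler characteristic $-\ell/N$. These contributions therefore cancel the terms with $N|k$ in $\ell\,\sJ_X(v)$. For $N\nmid k$ we have $g^k=g^{\pm1}$, so $c_{g^k}=c_g$.
\end{proof}

\subsection{Toda's equation}
\begin{thm}\label{thm:Toda}
The invariants $\sJ_\CX(v)$ do not depend on the polarization, and
\begin{align*}
\sZ={}&\prod_{r\geq0,\ \beta>0,\ n\geq0}\exp\big((n+2r)\,\sJ_\CX(r,\beta,r+n)\,Q^\beta p^n\big)\\
&\times\prod_{r>0,\ \beta>0,\ n>0}\exp\big((n+2r)\,\sJ_\CX(r,\beta,r+n)\,Q^\beta p^{-n}\big).
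\end{align*}
\end{thm}

\begin{proof}
Toda proves these statements for unweighted Euler characteristics on $S\times\p^1$ \cite[Thm.~1.1 and Sec.~1.4]{Toda}. For other base curves, in particular for $S\times E$, see \cite{GST,ObRed}. His proof constructs a chain of weak stability conditions on the category generated by sheaves on fibers and line bundles from the base. The semistable objects of rank one are stable pairs at one end of the chain and line bundles at the other. Harder--Narasimhan filtrations give identities in Hall algebras. These are integrated by a homomorphism to the Lie algebra with bracket
\begin{equation}\label{bracket}
[y^w,y^{w'}]=\chi(w,w')\,y^{w+w'},
\end{equation}
where $w,w'$ are classes on the product. We show that our signed sums satisfy the same identities in the same Lie algebra.

\emph{Step 1.} The hearts and stability conditions involved are $G$-invariant, since $g$ acts trivially on $\Pic(S)$. Call an object on $\CX$ semistable if its pullback to $S\times E$ is semistable. Harder--Narasimhan filtrations are unique, so they descend to $\CX$. The linearizations of a bounded family of complexes without negative self-extensions form a bounded family. Hence Toda's Hall algebra identities, and his descriptions of the semistable objects at the ends of the chain, hold on $\CX$.

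\emph{Step 2.} By \cite{BKR}, $\CX$ is derived equivalent to a smooth projective Calabi--Yau threefold with $H^1(\CO)=0$. So Behrend-weighted integration is a Lie algebra homomorphism \cite{JS,TodaHall}. It sends $\epsilon_\alpha$ to $-\DT(\alpha)\lambda^\alpha$, where
\[ [\lambda^\alpha,\lambda^{\alpha'}]=(-1)^{\chi(\alpha,\alpha')}\chi(\alpha,\alpha')\,\lambda^{\alpha+\alpha'}. \]
By \eqref{quadratic} the elements $y^\alpha=\sg(\alpha)\lambda^\alpha$ satisfy \eqref{bracket} with the Euler form of $\CX$.

Let $\bar\alpha$ be the pullback of $\alpha$ to $S\times E$, and define a linear map by $\Phi(y^\alpha)=\frac1Ny^{\bar\alpha}$. We have $\sum_\rho\chi(\alpha,\alpha'\otimes\rho)=\chi(\bar\alpha,\bar\alpha')$. It follows that
\[ \Phi[A,B]=[\Phi A,\Phi B] \]
whenever $B$ is invariant under tensoring with the characters of $G$. The identities involve only ranks zero and one, so every bracket in them has an entry of rank zero. That entry is built from sums over all semistable objects with a given underlying class, so it is invariant. Thus the numbers $-\frac1N\sum_{\bar\alpha=w}\sg(\alpha)\DT(\alpha)$ obey the wall-crossing formulas used by Toda.

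\emph{Step 3.} The Euler form of $S\times E$ vanishes on pairs of fiber classes. So in rank zero these numbers are independent of the stability condition, and in particular of the polarization. They are also unchanged by shifts and by tensoring with line bundles from $S$, since these functors lift to $\CX$ and preserve $\sg$. Let $\sN(r,\beta,n)$ be the number for the Chern character $(r,\beta,n)$ on $S$. As in \cite{Toda}, comparison with the large volume limit gives $\sN(r,\beta,n)=\sJ_\CX(v)$, where $v=\pm(r,\beta,r+n)$ is chosen positive.

In rank one let $x$ record the degree over $E$. The line bundles from $[E/G]$ are rigid, and there is the same finite number $c>0$ of them in each degree. By Lemma~\ref{lemma:sign}, twisting by them produces the factor $\Delta=c\sum_{r\in\BZ}x^r$. We drop the overall factor $-1/N$. The identities listed in \cite[Sec.~1.4]{Toda} then read
\begin{align*}
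\sZ&=\mathsf L\cdot\prod_{\beta>0,\ n>0}\exp\big(n\,\sN(0,\beta,n)\,Q^\beta p^n\big),\\
\Delta\cdot\mathsf L&=\Delta\cdot\prod_{\beta>0,\ rn>0}\exp\big(|n+2r|\,\sN(r,\beta,n)\,x^rQ^\beta p^n\big)\prod_{\beta>0,\ r>0}\exp\big(2r\,\sN(r,\beta,0)\,x^rQ^\beta\big),
\end{align*}
where $\mathsf L$ is the signed series of limit semistable objects. Take the coefficient of $x^0$ in the second line. For $r,n<0$ we have $\sN(r,\beta,n)=\sJ_\CX(-r,\beta,-r-n)$, because by Proposition~\ref{prop:DT} the invariant depends only on the square and the divisibility. This gives the stated product.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:PT}}
Insert Proposition~\ref{prop:DT} into the logarithm of Theorem~\ref{thm:Toda}. The classes with $r=n=0$ have coefficient zero, and all others admit a generic polarization. Replacing $(r,\beta,n)$ by $k(r,\beta,n)$ gives
\[ \log\sZ=\ell\sum_{N\nmid k}\frac1k\sum_{\beta>0}\ \sum_{r,n}(|n|+2r)\,c_g\Big(\frac{\beta^2}2-r(r+|n|)\Big)\,p^{kn}Q^{k\beta}, \]
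where $r\geq0$ for $n\geq0$ and $r>0$ for $n<0$. A non-zero term has $\beta^2\geq-2$, so $\beta$ is effective if and only if $k\beta$ is. By \eqref{thetaexp} the inner sum is the coefficient of $q^{\beta^2/2}$ in $1/(\Theta(p^k,q)^2\eta_g(q))$.

Finally, $N$ is prime and $g$ has trace $a=e(S^g)$ on $H^*(S,\BQ)$. Hence $\det(1-gq)=(1-q)^a(1-q^N)^{(24-a)/N}$, which gives the expression for $\eta_g$. \qed

\subsection{Computations I: The Enriques surface}\label{subsec:Enriques}
Let $g$ be an Enriques involution. Then $a=0$ and $\eta_g=\eta(q^2)^{12}$. So $c_g(d)=e(\Hilb^{(d+1)/2}Y)$ for odd $d$, and $c_g(d)=0$ for even $d$. A vertical class is determined by a Chern character $(r,\beta,n)$ on $Y$. It has sign $(-1)^r$ and $v^2/2=\beta^2-2rn-r^2$. Proposition~\ref{prop:DT} becomes
\[ \DT_\CX(r,\beta,n)=8\sum_{\substack{k|(r,\beta,n)\\ k\text{ odd}}}\frac1{k^2}\,e\Big(\Hilb^{\frac{\beta^2-2rn-r^2}{2k^2}+\frac12}Y\Big), \]
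where terms with a non-integral exponent are zero. This is the result of \cite{ObKM}.

Every curve class on $S$ has square divisible by $4$. So only the odd powers of $q$ in \eqref{thetaexp} contribute to Theorem~\ref{thm:PT}; these are the terms with $r$ odd and $n$ even. Write $\beta$ and $n$ for the curve class and the Euler characteristic on the quotient, and replace $p^2$ by $p$. We obtain
\[ \sum_{\beta,n}\PT_{n,\beta}(-p)^nQ^\beta=\Exp^{(2)}\Big(8\sum_{\beta>0}\ \sum_{\substack{r\geq1\text{ odd}\\ n\in\BZ}}(|n|+r)\,e\big(\Hilb^{\frac{\beta^2-2r|n|-r^2+1}2}Y\big)\,p^nQ^\beta\Big). \]
This is the Klemm--Mari\~no formula for the Enriques Calabi--Yau threefold. It is the fourth power of the local formula \cite[Thm.~1.2]{ObI}.

\subsection{Computations II: The double plane}
Let $S\to\p^2$ be branched along a very general sextic $C$, let $g$ be the covering involution, and let $h$ be the pullback of a line. Then $a=-18$ and
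\[ \frac1{\eta_g}=\frac{\eta(q)^{18}}{\eta(q^2)^{21}}=q^{-1}-18+156\,q+\cdots. \]
By Theorem~\ref{thm:PT} the coefficient of $Q^h$ in $\sZ$ is
\[ 4\Big(3(p+p^{-1})-36+\frac{156\,p}{(1-p)^2}\Big)=4\big(3p^{-1}-36+159\,p+\cdots\big). \]
These three terms can be checked directly. Over each of the four fixed points of $E$, the moduli space of stable pairs is the fixed locus in the relative Hilbert scheme of $n+1$ points on the curves in $|h|$. Its components are smooth and have $\sg(\alpha)=-1$. They are as follows.
\[
\begin{array}{c|c|c|c|c}
n&\text{component}&\dim&\chi(\alpha)&e\\ \hline
-1&|h|\cong\p^2&2&1&3\\
0&\p^1\text{-bundle over }C&2&1&-36\\
1&\p^1\text{-bundle over }\p^2&3&2&6\\
1&\Sym^2C&2&1&153
\end{array}
\]
In every row $(-1)^{\dim+\chi(\alpha)}\sg(\alpha)=1$. The Euler characteristics add up to $3$, $-36$ and $159$, in agreement with the formula.

\end{document}
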